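\documentclass[a4paper,11pt]{article}

\usepackage{geometry}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tM}{\widetilde{M}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\hol}{hol}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
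\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\bar}{\overline}

\title{On Anosov automorphisms of rigid geometric structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a topologically transitive Anosov diffeomorphism which preserves a rigid geometric structure is smoothly conjugate to an affine map of an infranilmanifold. Nothing is assumed about the topology of the closed manifold, the regularity of the stable and unstable foliations, or the completeness of the structure. In particular, a closed pseudo-Riemannian manifold with an Anosov isometry is an infranilmanifold. For affine connections, this removes the smoothness assumption on the foliations from a theorem of Benoist and Labourie.
\end{abstract}

\tableofcontents

\section{Introduction}

The theorems of Singer and Gromov on local automorphisms turn recurrence into local homogeneity. One would like to go further and identify the manifold and the dynamics. This article does so for Anosov diffeomorphisms.

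\subsection{Around the dense orbit theorem}

By a \textit{rigid geometric structure} we mean either a rigid structure of algebraic type in the sense of Gromov \cite{gromov}, or a Cartan geometry whose model is of algebraic type in the sense of \cite{pecastaing}. Examples are affine connections, pseudo-Riemannian metrics, projective structures, and conformal structures in dimension at least $3$. The following result is due to Gromov. Pecastaing deduced the version for Cartan geometries from his extension of Singer's theorem.

\begin{thm*}[\cite{gromov}, \cite{pecastaing}]
If the local automorphisms of a rigid geometric structure have a dense orbit, then the structure is locally homogeneous on an open dense subset.
\end{thm*}

This supports the expectation of D'Ambra and Gromov \cite{dambra_gromov} that closed manifolds whose rigid structure has many automorphisms can be classified. Anosov diffeomorphisms are the basic test case. Those which preserve a rigid structure are expected to be algebraic, in the following sense. Let $N$ be a simply connected nilpotent Lie group. An \textit{infranilmanifold} is a closed manifold $\Gamma \backslash N$, where $\Gamma < N \rtimes \Aut(N)$ acts freely and properly and $\Gamma \cap N$ has finite index in $\Gamma$. A diffeomorphism of $\Gamma\backslash N$ is \textit{affine} if it is induced by an element of $N \rtimes \Aut(N)$.

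The main result in this direction came after the work of Benoist, Foulon and Labourie on contact flows \cite{bfl}.

\begin{thm*}[\cite{bl}]
Let $f$ be a topologically transitive Anosov diffeomorphism which preserves an affine connection. If its stable and unstable foliations are $C^\infty$, then $f$ is smoothly conjugate to an affine map of an infranilmanifold.
\end{thm*}

In this theorem, as in later work on flows such as \cite{fang}, smoothness is what allows the foliations to be included in the geometric structure. A priori they are only H\"older continuous. On the topological side, it is a classical open problem whether every manifold with an Anosov diffeomorphism is homeomorphic to an infranilmanifold. This is known in codimension one (\cite{franks}, \cite{newhouse}), under pinching conditions \cite{brin_manning}, and under a polynomial global product structure \cite{hammerlindl}.

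\subsection{The classification theorem}

Our main result needs no assumption on the foliations or on the manifold.

\begin{thm}
\label{thm:main}
Let $M$ be a closed connected manifold endowed with a rigid geometric structure. Assume that some automorphism $f$ of the structure is a topologically transitive Anosov diffeomorphism. Then there is a $C^\infty$ diffeomorphism from $M$ onto an infranilmanifold which conjugates $f$, and every other automorphism of the structure, to an affine map.
\end{thm}

Transitivity is conjectured to hold for all Anosov diffeomorphisms, and we do not remove this hypothesis. It holds as soon as $f$ preserves a volume density. This gives the following consequence.

\begin{thm}
\label{thm:metric}
Let $f$ be an Anosov diffeomorphism of a closed connected manifold. If $f$ preserves a pseudo-Riemannian metric, or more generally a volume density and a rigid geometric structure, then $f$ is smoothly conjugate to an affine map of an infranilmanifold.
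\end{thm}

Let us describe the proof. The dense orbit theorem leads to a $(G,G/H)$-structure on all of $M$, where $G$ is algebraic and the holonomy is Zariski dense. This structure is not known to be complete, and its holonomy is not known to be discrete. The goal is to find an element of $\pi_1(M)$ whose holonomy lies in the unipotent radical $V$ of $G$.

Each stable leaf of $\tM$ determines a point in a flag manifold of the reductive group $R=G/V$. An extremal argument on chains in unstable leaves produces two leaves with the same flag, and Zariski density then produces exponentially many. By the law of large numbers, typical orbits on all these leaves follow the same ray in the symmetric space of $R$. The pigeonhole principle then gives elements of $\pi_1(M)$ whose image in $R$ is close to the identity. Their image is in fact trivial, because $f$ has only finitely many points of each period. These elements yield a fibration by nilmanifolds, and we conclude by induction on the dimension.

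Several steps adapt known ideas. Section \ref{ss:many} uses unipotent drift as in \cite{margulis}, and non-arithmeticity in the spirit of \cite{benoist2} and \cite{gr}. The tracking of a ray in Section \ref{ss:pigeonhole} is the geometric form of Oseledets' theorem (see \cite{km}). Section \ref{ss:zassenhaus} is modeled on the theorems of Zassenhaus and Auslander (\cite{raghunathan}, Chapter VIII).

\subsection{Organization of the paper}

Section \ref{s:background} collects the facts we quote. The algebraic model is built in Section \ref{s:model}, and its leaves are studied in Section \ref{s:leaves}. Section \ref{s:recurrence} contains the counting argument, and Theorem \ref{thm:main} is proved in Section \ref{s:proof}. The appendix derives the required law of large numbers from the one for independent random matrices.

\subsection*{Conventions and notations}

Manifolds, diffeomorphisms and geometric structures are $C^\infty$. An algebraic group is the group of real points of a linear algebraic group defined over $\R$. Its complex points are denoted by a bold letter and its Lie algebra by a fraktur letter. The letters $C$ and $c$ denote positive constants which may change from line to line.

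\section{Geometric and dynamical background}
\label{s:background}

\subsection{Rigid geometric structures}

A rigid geometric structure on $M$ comes with a principal bundle $\mathcal{P} \to M$, to which local automorphisms lift, and with an equivariant map $\kappa$ from $\mathcal{P}$ to a real algebraic variety. The structure group acts on this variety through an algebraic group, and $\kappa$ is invariant under local automorphisms. We only use the following two properties.

\begin{enumerate}
\item[(R1)] If $\kappa$ takes its values in a single orbit over a connected open set $U$, then the local Killing fields form a locally constant sheaf of finite dimensional Lie algebras on $U$, and they span $TU$.
\item[(R2)] There are a vector bundle $\mathcal{A} \to M$ with a linear connection, and a bundle map from $\mathcal{A}$ to the bundle of invariant vector fields of $\mathcal{P}$, such that the lift of any local Killing field $X$ is the image of a parallel section depending linearly on $X$.
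\end{enumerate}

For a Cartan geometry, $\mathcal{P}$ is the Cartan bundle and $\kappa$ consists of the curvature and enough of its derivatives. Then (R1) follows from Theorems 1 and 2 of \cite{pecastaing}, and (R2) is the linear system of Section 4.2.1 there. For Gromov's structures, $\mathcal{P}$ is a frame bundle of high order, $\kappa$ is a jet of the structure and $\mathcal{A}$ is a bundle of jets of vector fields; see \cite{gromov}, Section 1.6, and \cite{benoist1}, \cite{feres}.

\subsection{Anosov diffeomorphisms}
\label{ss:anosov}

Let $f$ be a topologically transitive Anosov diffeomorphism of a closed connected manifold $M$ of dimension $d$. We fix an adapted Riemannian metric. We write $d^s$, $d^u$ for the distances in the leaves $W^s$, $W^u$, and $W^s_\rho(x)$, $W^u_\rho(x)$ for leafwise balls. The following facts are classical (\cite{bowen}, \cite{hps}, \cite{rs}).

Periodic points are dense, and there are finitely many of each period. Every leaf is dense, so that a given unstable disc meets all stable balls of large enough radius, and vice versa. A nonempty invariant open set contains the leaves of its periodic points, and is therefore connected.

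The stable leaves carry the \textit{Margulis measure} $\mu$. It is invariant under unstable holonomy, $f$ multiplies it by a constant, and balls of a given radius have measure bounded above and below.

Let $\hat{M}$ be the bundle of nonzero $d$-forms of $M$. If $\nu \in \hat{M}$ lies over $x$, the \textit{lifted stable leaf} of $\nu$ is the set of $\nu'$ over $W^s(x)$ such that the ratio of $f^n_*\nu'$ to $f^n_*\nu$ tends to $1$ as $n \to +\infty$. It is a smooth section over $W^s(x)$, which depends continuously on $\nu$ in the $C^k$ topology on compact sets, for every $k$. Lifted unstable leaves are defined in the same way.

Let $\Lambda$ be the group of all lifts to $\tM$ of powers of $f$. The exponent is a homomorphism $t : \Lambda \to \Z$ with kernel $\Gamma = \pi_1(M)$. We fix a lift of $f$ and still call it $f$. Replacing $\Lambda$ by a subgroup of finite index amounts to replacing $f$ by a lift of one of its powers to a finite cover. Such a lift is again transitive.

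\subsection{Algebraic groups}

We refer to \cite{borel}. Orbits of algebraic actions are locally closed. The Zariski closure of a nonempty subsemigroup is a subgroup. Algebraic subgroups of unipotent groups are connected. An orbit of a unipotent group is an affine space, and the real points of the complex orbit of a real point form one real orbit. We will also use two closedness criteria for actions on affine varieties.

\begin{enumerate}
\item[(A1)] Orbits of unipotent groups are closed (Kostant, Rosenlicht).
\item[(A2)] The orbit of a point fixed by a maximal torus is closed (\cite{steinberg}, Section 2.13).
\end{enumerate}

Both also hold for real orbits, since the real points of a complex orbit are a finite union of real orbits, each open in this union.

\section{An algebraic model for the diffeomorphism}
\label{s:model}

\begin{dfn}
Let $U \subset M$ be a nonempty $f$-invariant open set, and let $\Lambda_U$ be the group of lifts of powers of $f$ to its universal cover $\tilde{U}$. A \textit{model} of $f$ over $U$ consists of algebraic groups $H<G$, a homomorphism $\hol : \Lambda_U \to G$, and an equivariant local diffeomorphism $\dev : \tilde{U} \to Y = G/H$.
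\end{dfn}

We let $\Lambda_U$ act on $G$-spaces through $\hol$, often without writing it.

\subsection{The model leaves}
\label{ss:frames}

Consider a model over $U$, and let $\hat{Y}$ be the bundle of nonzero $d$-forms of $Y$. Let $\kk \subset \g$ be a $G$-invariant subalgebra whose vector fields span $TY$. Evaluating forms on these fields gives a $G$-equivariant map
\begin{equation*}
\Phi_{\kk} : \hat{Y} \to \textstyle\bigwedge^d \kk^* \setminus \{0\}.
\end{equation*}

Let $p \in \tilde{U}$ be fixed by an element $\gamma \in \Lambda_U$ which lifts a positive power of $f$. We may assume that $\dev(p) = y_0 = eH$. The hyperbolic part of $\hol(\gamma)$ is $\exp(a)$ for some $a \in \h$, and $\ad a$ is invertible on $\g/\h$. In particular $\h$ is its own normalizer in $\g$. Let $N^+$ and $N^-$ be the unipotent subgroups of $G$ corresponding to the positive and to the negative eigenvalues of $\ad a$. Choose $\hat{y}_0 \in \hat{Y}$ over $y_0$ and set
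\begin{equation*}
\hat{L}^s = N^- \hat{y}_0, \qquad \hat{L}^u = N^+ \hat{y}_0.
\end{equation*}
These are the stable and unstable manifolds of $\hat{y}_0$ for $\gamma$, once $\gamma$ is multiplied by a scalar so as to fix $\hat{y}_0$. Hence the lifted leaves at $p$ develop onto scalar multiples of them.

The stabilizer of $\Phi_{\g}(\hat{y}_0)$ in $\mathbf{N}^\pm$ is connected and normalizes $\h$, so it fixes $\hat{y}_0$. Thus $\Phi_{\g}$ maps $\mathbf{N}^\pm \hat{y}_0$ isomorphically onto an orbit, which is closed by (A1). It follows that $\mathbf{N}^\pm \hat{y}_0$ is closed.

Let $Q^s$ be the algebraic group of elements of $G$ which send $\hat{L}^s$ to a scalar multiple of itself. Its Lie algebra contains the eigenspaces of $\ad a$ with eigenvalue $\leq 0$. Define $Q^u$ likewise, and set $H' = H \cap Q^s \cap Q^u$. We let $H$ act on jets at $\hat{y}_0$, multiplying each element by the scalar which makes it fix $\hat{y}_0$. By Noetherianity we can fix $k$ such that the stabilizers in $\mathbf{H}$ of the $k$-jets of $\hat{L}^s$ and $\hat{L}^u$ are $\mathbf{H}\cap\mathbf{Q}^s$ and $\mathbf{H}\cap\mathbf{Q}^u$.

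\begin{lem}
\label{lem:frames}
There is a continuous equivariant map $x \mapsto g_x H'$ from $\tilde{U}$ to $G/H'$ such that $g_x y_0 = \dev(x)$. Moreover $g_x \in Q^s$ for $x \in W^s(p)$, and $g_x \in Q^u$ for $x \in W^u(p)$.
\end{lem}

\begin{proof}
Let $J$ be the variety of pairs of $k$-jets at $\hat{y}_0$ of submanifolds whose tangent spaces project isomorphically onto complementary subspaces of $T_{y_0}Y$, of the stable and unstable dimensions. It is an iterated affine bundle over a variety of projectors, so it is affine. Develop the two lifted leaves at $x$ and bring them to $\hat{y}_0$. This defines an $H$-orbit $O(x) \subset J$, which is $\Lambda_U$-invariant and has continuous local representatives.

If $x_0$ has a dense orbit, every $O(x)$ lies in the closure of $O(x_0)$. So the set where $O(x)=O(x_0)$ is open, and it contains the lift $q$ of a periodic point. At $q$, the two leaves have the same description as at $p$. They are therefore preserved, up to scalars, by a maximal torus of the isotropy group containing the hyperbolic part of the return map. By (A2), $O(x_0)$ is closed, and $O(x) = O(p)$ for all $x$.

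We take for $g_x$ any element which carries the pair of jets of $(\hat{L}^s,\hat{L}^u)$ to the developed pair at $x$, up to a scalar. If $x \in W^s(p)$, then $\dev(x) = ny_0$ with $n \in N^-$, and $n^{-1}g_x \in H$ preserves the $k$-jet of $\hat{L}^s$. Hence $g_x \in Q^s$. The unstable case is the same.
\end{proof}

The next lemma says that the fields of $\kk$ cannot degenerate along a leaf, even if the leaf leaves $U$.

\begin{lem}
\label{lem:nondegenerate}
Let $\omega$ be a $C^1$ path in a stable or unstable leaf of $M$, starting at $x \in U$. There are paths $\omega_j$ in $U$, converging to $\omega$ in the $C^1$ topology, with the following property. If a chart of the model at $x$ is continued along $\omega_j$, then $|\Phi_{\kk}|$ is bounded below on the unit $d$-forms over $\omega_j$, uniformly in $j$.
\end{lem}

\begin{proof}
Say the leaf is stable. Take the $\omega_j$ in the projection of $W^s(p)$, which is dense and contained in $U$. Let $x_j$ be their origins, seen in a fixed sheet of $\tilde{U}$ near $x$. We can choose the $g_{x_j}$ in a compact set. By Lemma \ref{lem:frames}, the lifted leaf of a unit form at $x_j$ is sent by $\Phi_{\kk}$ into $b_j\, g_{x_j} N^- \Phi_{\kk}(\hat{y}_0)$, where the scalars $b_j^{\pm 1}$ are bounded. By (A1), this set stays away from $0$. Finally, the forms of this lifted leaf over $\omega_j$ have norm bounded above and below, by continuity of lifted leaves.
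\end{proof}

\subsection{Models over the whole manifold}

\begin{prop}
\label{prop:model}
\begin{enumerate}
\item If $f$ preserves a rigid geometric structure, it has a model over $M$. One can take $G<\Aut(\g)$, where $\g$ is a Lie algebra of vector fields of $\tM$ preserved by all lifts of automorphisms of the structure.
\item In any model over $M$, one can replace $G$ by the Zariski closure of $\hol(\Lambda)$, and $Y$ by an open orbit of this closure.
\end{enumerate}
\end{prop}

\begin{proof}
1. Over a dense orbit of $f$, the map $\kappa$ takes its values in one orbit $\mathcal{O}$. All its values lie in $\bar{\mathcal{O}}$, so the set $U$ over which they lie in $\mathcal{O}$ is open. By (R1), the Killing fields of $\tilde{U}$ form a transitive Lie algebra $\kk$. Let $\kk_p$ be its isotropy algebra at a lift $p$ of a periodic point.

The germs of diffeomorphisms which fix $p$ and normalize $\kk$ form the algebraic group $\Aut(\kk,\kk_p)$. Let $\h$ be its Lie algebra. The germs of vector fields which normalize $\kk$ form the finite dimensional algebra $\g = \kk + \h$. By local homogeneity they extend to $\tilde{U}$. The group $\Aut(\kk,\kk_p)$ acts algebraically on $\g$ and contains the return map at $p$. So $\h$ contains the logarithm $a$ of the hyperbolic part of this map, and $\ad a$ is invertible on $\g/\h$.

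It follows that $\h$ is its own normalizer, that $\g$ has trivial center, and that $\g$ is spanned by $\h$ and by $\ad$-nilpotent elements. Hence $\ad \g$ is an algebraic Lie algebra (\cite{borel}, Section 7). Let $G$ be the algebraic subgroup of $\Aut(\g)$ generated by the inner automorphisms and $\Aut(\kk,\kk_p)$. Its Lie algebra is $\ad\g \simeq \g$. It contains the automorphisms induced by $\Lambda_U$, since these preserve $\kk$ and send $\h$ to an inner conjugate. Sending a point to its isotropy algebra is an equivariant local diffeomorphism from $\tilde{U}$ to the $G$-orbit of $\h$. This is a model over $U$.

We now show that $U=M$. Let $\omega$ and $\omega_j$ be as in Lemma \ref{lem:nondegenerate}. By (R2), a basis of $\kk$ gives sections of $\mathcal{A}$ along $\omega_j$, bounded uniformly in $j$. Together with the lower bound on $\Phi_{\kk}$, this shows that the velocity of $\omega_j$ is a combination of these Killing fields with bounded coefficients. The same combination of their lifts defines a lift of $\omega_j$ to $\mathcal{P}$ along which $\kappa$ is constant. We can start these lifts in a compact part of one level set of $\kappa$, and they then remain in a compact set. In the limit, $\kappa$ takes a value in $\mathcal{O}$ over the endpoint of $\omega$. Thus $U$ is saturated by both foliations, and $U=M$.

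2. Let $G'$ be the Zariski closure. Since $\Lambda$ has a dense orbit in $\tM$, some orbit of $G'$ is open and meets $\dev(\tM)$. So the set $U \subset M$ where $\g'$ spans the tangent space is nonempty, open and invariant, and $G'$ gives a model over $U$. The map $\Phi_{\g'}$ extends continuously to $\hat{Y}$, and vanishes exactly where $\g'$ does not span. By Lemma \ref{lem:nondegenerate}, $U$ is saturated by both foliations. Hence $U=M$.
\end{proof}

From now until Section \ref{ss:end}, we fix a model over $M$ in which \textit{$G$ is Zariski connected and $\hol(\Lambda)$ is Zariski dense}. Any model over $M$ yields such a model after passing to a normal subgroup of finite index in $\Lambda$. We denote by $V$ the unipotent radical of $G$, and by $r : G \to R = G/V$ the projection.

\section{Leaves and flags}
\label{s:leaves}

We now work in $\tM$, and write $\ell(x)$ and $u(x)$ for the stable and unstable leaves of $x$. We keep the notations of Section \ref{ss:frames}, and set $\ell_0=\ell(p)$, $u_0 = u(p)$. Every statement of this section has a counterpart with stable and unstable exchanged.

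Let $X^s = G/Q^s$, with base point $o$, and $X^u = G/Q^u$. The maps
\begin{equation*}
D^s(x) = g_xQ^s, \qquad D^u(x) = g_xQ^u
\end{equation*}
are continuous and equivariant. The first is constant on the translates of $\ell_0$, hence on every stable leaf, and the second is constant on every unstable leaf. The groups $P = r(Q^s)$ and $r(Q^u)$ are parabolic in $R$. The projections of $D^s(\ell)$ and $D^u(u)$ to the corresponding flag manifolds are called the \textit{flags} $\xi(\ell)$ and $\eta(u)$ of the leaves $\ell$ and $u$.

\subsection{Transversality and contraction}

We say that $gQ^s$ and $g'Q^u$ are \textit{transverse} if $g'^{-1}g \in Q^uQ^s$. This is a Zariski open condition, and $D^s(x)$ is always transverse to $D^u(x)$. Let $\cC = Q^u o$ be the set of points of $X^s$ transverse to the base point of $X^u$.

\begin{lem}
\label{lem:cell}
We have $\cC = N^+o$, and this set is $V$-invariant. In particular, transversality depends only on flags.
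\end{lem}

\begin{proof}
The group $\mathbf{Q}^u$ is an extension of a parabolic group by a unipotent group, so it is connected. Its orbit $\mathbf{Q}^u y_0=\mathbf{N}^+y_0$ is simply connected, so $\mathbf{Q}^u\cap \mathbf{H}$ is connected too. The latter group acts on the affine space of $k$-jets at $\hat{y}_0$ of submanifolds whose projection is complementary to $N^+y_0$.

In the orbit of the jet of $\hat{L}^s$, the orbit under $\mathbf{N}^+\cap\mathbf{H}$ is closed by (A1). It is also open, because the eigenvectors of $\ad a$ with eigenvalue $\leq 0$ are tangent to $Q^s$. So the two orbits coincide, and $\mathbf{Q}^u = \mathbf{N}^+\mathbf{H}'$. This gives $\cC = N^+o$. The $V$-invariance follows from $V = (V\cap N^+)(V \cap Q^s)$ and the normality of $V$.
\end{proof}

\begin{lem}
\label{lem:delta}
The set $\Delta = \{\delta \in \Lambda : \delta \ell_0 \text{ meets } u_0\}$ generates $\Lambda$, and $\hol(\Delta)$ is Zariski dense in $G$. The image by $D^s$ of any unstable disc is Zariski dense in $X^s$.
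\end{lem}

\begin{proof}
Let $\Lambda'$ be the group generated by $\Delta$, and $\Omega$ the union of the stable leaves which meet $\Lambda'u_0$. The translates of this open set cover $\tM$. A leaf $\alpha \ell_0$ lies in $\Omega$ only if $\alpha \in \Lambda'$, and the leaves $\alpha\ell_0$, $\alpha\in\Lambda$, are dense. Hence $\alpha\Omega$ meets $\Omega$ only if $\alpha\in\Lambda'$. As $\tM$ is connected, $\Lambda'=\Lambda$.

If $\delta,\delta' \in \Delta$, then $\gamma^{-j}\delta'\ell_0$ tends to $\ell_0$, so that
\begin{equation}
\label{eq:delta}
\delta\gamma^{-j}\delta' \in \Delta \quad \text{for all large } j.
\end{equation}
The identity is in the Zariski closure of $\{\hol(\gamma)^{-j} : j \geq j_0\}$. Thus the Zariski closure of $\hol(\Delta)$ is a semigroup, hence a group, hence $G$.

The Zariski closure of $D^s(W^u_\rho(p))$ is independent of $\rho$ for small $\rho$. It is then $\gamma$-invariant, so it contains $D^s(u_0) \supset \Delta o$ and equals $X^s$. The general case follows, since any unstable disc meets a translate of $\ell_0$.
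\end{proof}

Choose the representatives $g_x$ so that $x \mapsto g_x$ is locally bounded and $\Gamma$-equivariant. Then $g_x^{-1}g_y$ is bounded in terms of the distance from $x$ to $y$. Define a cocycle $h_n(x) \in H'$ by $f^{-n}g_x = g_{f^{-n}x}h_n(x)$.

The group $Q^uV$ acts algebraically on the affine space $\cC$. A finite dimensional invariant space of polynomials containing the coordinates gives a proper embedding $\iota$ of $\cC$ into a normed vector space, on which $Q^uV$ acts affinely. We may assume that $\iota(o) = 0$ and that $\iota(\cC)$ spans. Then $H'$ acts linearly. For $y \in u(x)$ we set
\begin{equation*}
w_x(y) = \iota\big(g_x^{-1}D^s(y)\big), \qquad \text{so that} \qquad w_{f^{-n}x}(f^{-n}y) = h_n(x)\,w_x(y).
\end{equation*}

\begin{lem}
\label{lem:proper}
\begin{enumerate}
\item There is $c_0>0$ such that $\|h_n(x)\| \leq Ce^{-c_0n}$ for all $x$ and all $n \geq 0$.
\item If $y\in u(x)$ and $n \geq C\log(2+|w_x(y)|)$, then $d^u(f^{-n}x,f^{-n}y) \leq 1$. The map $D^s$ is injective on each unstable leaf.
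\item Let $Q\supset Q^s$ be a closed subgroup of $G$ and $\pi(x) = g_xQ$. Assume that $\pi$ is injective on each unstable leaf. If $y \in u(x)$ and $g_x^{-1}\pi(y)$ stays in a compact subset of $N^+Q/Q$, then $d^u(x,y)$ stays bounded.
\end{enumerate}
\end{lem}

\begin{proof}
1. By Lemma \ref{lem:delta}, the vectors $w_x(y)$ with $y \in W^u_1(x)$ contain a basis. By compactness of $M$ this basis can be taken uniformly nondegenerate. Its image by $h_n(x)$ tends uniformly to $0$, because $D^s$ is continuous. So $\|h_n(x)\|$ tends uniformly to $0$, and exponentially fast by the cocycle relation.

2. If $w_x(y)=0$, then $\dev(y) \in g_x(Q^s\cap Q^u)y_0$. The set $(Q^s\cap Q^u)y_0$ consists of transverse intersection points of $N^-y_0$ and $N^+y_0$, so it is discrete. Hence there is $\rho \leq 1$ such that $w_x(y) \neq 0$ when $0<d^u(x,y)\leq \rho$. Choose $\rho'>0$ such that the backward orbit of any pair at distance more than $\rho$ visits the set $\rho' \leq d^u \leq \rho$. On this set $|w| \geq c$ by compactness. If the visit occurs at time $n$, then $c \leq Ce^{-c_0n}|w_x(y)|$. Both claims follow.

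3. The proof is the same. On the set $\rho' \leq d^u\leq \rho$, the point $g_x^{-1}\pi(y)$ stays away from the base point, whereas $h_n$ contracts compact subsets of $N^+Q/Q$ uniformly to the base point.
\end{proof}

We will use two consequences without further mention. First, a stable leaf meets an unstable leaf at most once. Second, two points of a leaf which are at bounded distance in $\tM$ are at bounded distance in the leaf, since $w_x(y)$ is then bounded.

\subsection{Parallel leaves}

\begin{lem}
\label{lem:continuation}
Let $(x_\tau)_{0\leq\tau\leq 1}$ be a path in $\tM$. Assume that a stable leaf $\ell$ meets $u(x_0)$, and that $\xi(\ell)$ is transverse to $\eta(u(x_\tau))$ for all $\tau$. Then $\ell$ meets $u(x_1)$.
\end{lem}

\begin{proof}
The set of $\tau$ such that $\ell$ meets $u(x_\tau)$ is open. For such $\tau$, let $z_\tau$ be the intersection point. The points $D^u(z_\tau) = D^u(x_\tau)$ lie in a compact set of points transverse to $D^s(\ell)$. By Lemma \ref{lem:proper}, $z_\tau$ stays in a compact part of $\ell$. Then $d^u(x_\tau,z_\tau)$ is bounded, so the set is also closed.
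\end{proof}

\begin{dfn}
Two stable leaves are \textit{parallel} if they have the same flag and meet a common unstable leaf.
\end{dfn}

By Lemma \ref{lem:continuation}, parallel leaves meet exactly the same unstable leaves. So parallelism is a $\Lambda$-invariant equivalence relation, and unstable holonomy is a $\mu$-preserving homeomorphism between any two parallel leaves. Its distortion is controlled in terms of the sets
\begin{equation*}
S_n(x) = f^{-n}W^s_1(f^nx).
\end{equation*}

\begin{lem}
\label{lem:distortion}
For every $\rho$ there is an integer $m$ with the following property. If $x' \in W^u_\rho(x)$ and $\ell(x')$ is parallel to $\ell(x)$, then the holonomy sends $S_n(x)$ into $S_{mn}(x')$ for all $n \geq 1$.
\end{lem}

\begin{proof}
We use the stable counterpart $w'$ of $w$, defined with $D^u$. Let $y \in S_n(x)$ and let $y'$ be its image. The cocycle relation gives $|w'_x(y)| \leq e^{Cn}$. The element $g_{x'}^{-1}g_x$ is bounded, and it lies in $Q^sV$ because the flags agree. As $D^u(y')=D^u(y)$, this element acts by a bounded affine map sending $w'_x(y)$ to $w'_{x'}(y')$. We conclude by Lemma \ref{lem:proper}.
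\end{proof}

\begin{prop}
\label{prop:parallel}
There exist two distinct parallel stable leaves.
\end{prop}

\begin{proof}
We first find $x$ and $x' \in u(x)\setminus\{x\}$ such that $\ell(x')$ meets every unstable leaf that $\ell(x)$ meets. Call \textit{$n$-chain} a finite sequence in an unstable leaf whose image by $f^n$ has steps of length at most $1$. Let $k_n$ be the least number of steps of an $n$-chain whose endpoints are at distance at least $1$. Then $k_n \to \infty$. Take a minimal chain for each $n$. After translating by $\Gamma$ and extracting, these chains converge to a compact subset $Z$ of an unstable leaf, and their endpoints converge to distinct points $x,x'$.

Let $z \in \ell(x)$ be such that all stable leaves through $Z$ meet $u(z)$. For large $n$, our $n$-chain projects to $u(z)$ along stable paths of length bounded independently of $n$. The images of these paths by $f^n$ are very short, so the image by $f^n$ of the projected chain has steps of length at most $2$. Subdividing, we get an $n$-chain with $2k_n$ steps. Cut it into three pieces with fewer than $k_n$ steps each. By minimality each piece has diameter at most $1$. Hence the projection of $Z$ lies in $W^u_3(z)$.

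This bound does not depend on $z$. So the stable leaves through $Z$ also meet $u(z')$ for all $z'$ in a stable ball of uniform radius around $z$. By connectedness they meet $u(z)$ for every $z \in \ell(x)$, as wanted.

Suppose now that the proposition is false, so that $\xi$ is injective on each unstable leaf. By Lemma \ref{lem:delta}, any flag in $R/P$ is transverse to the flag of some unstable leaf through any given stable ball of radius $1$. By compactness of $R/P$ and of $M$, we can therefore choose $z_n \in W^s_1(f^nx)$ such that $g_{z_n}^{-1}\xi(\ell(f^nx'))$ stays in a compact subset of $r(N^+)P/P$.

The leaf $\ell(f^nx')$ meets $u(z_n)$ at a point $y_n$. By Lemma \ref{lem:proper}(3), $y_n$ is at bounded distance from $f^nx$. Then $d^s(fy_n,y_{n+1})$ is bounded, and so is $d^s(y_n,f^nx')$, because $f$ contracts stable leaves. Thus $f^nx$ and $f^nx'$ stay at bounded distance in $\tM$, hence in their unstable leaf. This is absurd.
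\end{proof}

\section{Recurrence of the holonomy}
\label{s:recurrence}

This section is devoted to the following statement. We also write $r$ for $r \circ \hol$.

\begin{prop}
\label{prop:recurrence}
Let $B \subset \tM$ be a stable disc and $\Theta$ a neighbourhood of the identity in $R$. There is $\delta \in \Gamma\setminus\{1\}$ with $r(\delta)\in\Theta$ which sends some unstable leaf meeting $B$ to an unstable leaf meeting $B$.
\end{prop}

An element of $R$ is \textit{$\R$-regular} if its hyperbolic part is conjugate into an open Weyl chamber. We choose the periodic point $p$ so that $r(\gamma)$ is $\R$-regular, which is possible by the appendix. Let $A = \exp\mathfrak{a}$ be the identity component of the maximal split torus of $R$ containing its hyperbolic part. We still write $N^\pm$ for $r(N^\pm)$. Then $P$ contains the minimal parabolic subgroup $Z_R(A)N^-$.

Take an Iwasawa decomposition $R = KAN^-$, and define $\sigma : R \to \mathfrak{a}$ by $g \in K\exp(\sigma(g))N^-$. Put $z(g) = g^{-1}K$ in the symmetric space $R/K$, which has nonpositive curvature. We view $\sigma$ and $z$ as functions on $\Lambda$ through $r$.

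Fix a compact set of $\tM$ which projects onto $M$. For $x\in\tM$ and $n \in \Z$, choose $\alpha_n(x) \in \Lambda$ with $t(\alpha_n(x)) = n$ which sends $x$ into this compact set. The next lemma is proved in the appendix.

\begin{lem}
\label{lem:lln}
There is $\lambda \in \mathfrak{a}$, on which the roots of $N^-$ are nonnegative, with the following property. Say that $x$ is $(n,\epsilon)$-typical if
\begin{equation*}
|\sigma(\alpha_0(x)) - \sigma(\alpha_n(x)) - n\lambda| \leq \epsilon n \quad\text{and}\quad \mathrm{dist}\big(z(\alpha_0(x)),z(\alpha_n(x))\big) \leq n|\lambda|+\epsilon n.
\end{equation*}
For every $\epsilon>0$ and all large $n$, these points have relative $\mu$-measure at least $1-\epsilon$ in each set $S_n(y)$, $y \in \tM$.
\end{lem}

\subsection{Many parallel leaves}
\label{ss:many}

We first measure the difference of two parallel leaves by a vector. Choose connected $Q^s$-invariant subgroups
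\begin{equation*}
V\cap Q^s = V_0 \subset V_1 \subset \cdots \subset V_q = V
\end{equation*}
such that $V_{i-1}$ is normal in $V_i$ and $E_i = V_i/V_{i-1}$ is an irreducible $Q^s$-module. To get $V_i$, take an irreducible submodule of the center of $N_V(V_{i-1})/V_{i-1}$. The action of $Q^s$ on $E_i$ factors through $P$. Put $X_i = G/Q^sV_i$. Then $X_0=X^s$, $X_q = R/P$, and $X_{i-1}\to X_i$ is an affine bundle directed by the pullback of $\E_i = R\times_P E_i$.

Let $\pi_i : \tM \to X_i$ be induced by $D^s$. The map $\pi_0$ is injective on all unstable leaves, and by Proposition \ref{prop:parallel} the map $\pi_q$ is not. Fix the first $i$ for which $\pi_i$ is not, and write $E = E_i$, $\E=\E_i$. We endow $\E$ with a $K$-invariant Euclidean norm. Since $E$ is a subquotient of $T_oX^s$, Lemma \ref{lem:proper}(1) gives
\begin{equation}
\label{eq:expansion}
|\alpha_n(x)v| \geq c\,e^{c_0n}|\alpha_0(x)v| \qquad \text{for } v \in \E_{\xi(\ell(x))} \text{ and } n \geq 0.
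\end{equation}

If $\ell'$ is parallel to $\ell$ and $\pi_i(\ell') = \pi_i(\ell)$, the difference $v = \pi_{i-1}(\ell')-\pi_{i-1}(\ell)$ lies in $\E_{\xi(\ell)}$ and determines $\ell'$. We write $\ell' = \ell+v$, and denote by $F(\ell)$ the set of these vectors. Then
\begin{equation*}
F(\alpha\ell) = \alpha F(\ell) \ \text{ for } \alpha\in\Lambda, \qquad F(\ell+v) = F(\ell)-v.
\end{equation*}
By Lemma \ref{lem:proper}(3) for $\pi_{i-1}$, the leaf $\ell(x)+v$ meets $u(x)$ at a distance from $x$ which is bounded in terms of $|\alpha_0(x)v|$. In particular, the set of pairs $(x,v)$ with $v \in F(\ell(x))$ is closed.

We identify $E$ with the fiber of $\E$ at $\xi(\ell_0)$. As $E$ is irreducible, its $N^-$-fixed vectors form a single weight space $E_\chi$ of $\mathfrak{a}$. It is the weight space on which $\gamma$ expands least. For $g\in R$ we have
\begin{equation}
\label{eq:conformal}
|gv| = e^{\chi(\sigma(g))}|v| \qquad \text{for all } v \in E_\chi.
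\end{equation}

\begin{lem}
\label{lem:many}
There is $c_1>0$ such that, for all large $s$ and all $\rho>0$, the set $F_0 = F(\ell_0)\cap E_\chi$ contains at least $e^{c_1s}$ vectors of norm at most $\rho$, at mutual distance at least $\rho e^{-s}$.
\end{lem}

\begin{proof}
\textit{Step 1: $F(\ell_0) \neq \{0\}$.} By the choice of $i$, some $F(\ell)$ contains a nonzero vector. Apply large powers of $f$, and use (\ref{eq:expansion}) and the density of stable leaves. We obtain leaves $\ell_n$ meeting $W^u_1(p)$ and vectors $v_n \in F(\ell_n)$ with $|v_n|\to\infty$. Choose $j_n\to\infty$ such that $1\leq |\gamma^{-j_n}v_n| \leq C$. Any limit of these vectors lies in $F(\ell_0)$.

\textit{Step 2: $F_0 \neq \{0\}$.} Let $\Delta^\circ$ be the set of $\delta\in\Delta$ such that $r(\delta)$ lies in the open Bruhat cell. We then write
\begin{equation*}
r(\delta) = n^+_\delta\, l_\delta\, n^-_\delta \in N^+Z_R(A)N^-.
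\end{equation*}
By Lemma \ref{lem:delta}, $r(\Delta^\circ)$ is Zariski dense. Let $v \in F(\ell_0)\setminus\{0\}$, and let $v_\infty$ be a limit of $\gamma^nv/|\gamma^nv|$ along a subsequence. The span of $N^-v_\infty$ contains a nonzero $N^-$-fixed vector. So we can choose $\delta \in \Delta^\circ$ such that $n^-_\delta v_\infty$ has a nonzero component in $E_\chi$.

Choose $j_n \to \infty$ such that $\gamma^{-j_n}l_\delta n^-_\delta\gamma^nv$ has norm in $[1,C]$. Since $E_\chi$ is the least contracted weight space, these vectors subconverge to a nonzero vector of $E_\chi$. Now $\gamma^{-j}n^+_\delta\gamma^j \to 1$ in $R$, so the vectors $\gamma^{-j_n}\delta\gamma^nv \in F(\gamma^{-j_n}\delta\ell_0)$ have the same limit. As $\gamma^{-j_n}\delta\ell_0\to\ell_0$, this limit is in $F_0$.

\textit{Step 3: the case where $\chi$ vanishes on all coroots.} Then $E = E_\chi$, the weight $\chi$ extends to a homomorphism $R\to\R$, and $|gv| = e^{\chi(g)}|v|$ on all of $\E$. Using powers of $\gamma$, we see that $F(\ell_0)$ meets every annulus $\rho \leq |v|\leq C\rho$. The same holds, with the same $C$, for all translates of $\ell_0$, and then for all leaves by closedness.

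Start from $\ell_0$. At stage $j \geq 1$, either keep the current leaf or add to it a vector of norm between $\rho(10C)^{-j}$ and $C\rho(10C)^{-j}$. After $j$ stages we have $2^j$ elements of $F_0$, of norm at most $\rho$ and at mutual distance at least $\frac12\rho(10C)^{-j}$.

\textit{Step 4: the case where $\chi(\beta^\vee)\neq 0$ for some root $\beta$.} It suffices to show that $F_0$ contains vectors of every norm. On the open Bruhat cell, set $\varphi(n^+ln^-) = \chi(\sigma(l))$. A power of $e^\varphi$ is a rational function on $R$, namely the square of the determinant of $l$ on $E_\chi$.

For $v \in F_0$ and $\delta \in \Delta^\circ$, any limit of $\gamma^{-j}\delta\gamma^jv$ lies in $F_0$ and has norm $e^{\varphi(\delta)}|v|$. So the closed set $\{\log|v| : v \in F_0\setminus\{0\}\}$ is stable under adding elements of $\varphi(\Delta^\circ)$. The closed semigroup generated by $\varphi(\Delta^\circ)$ contains $\pm\varphi(\gamma) \neq 0$, so it is a group. We must show that it is not discrete.

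Suppose it is. For $\delta,\delta'\in\Delta^\circ$ and large $j$, we have $\delta\gamma^{-j}\delta' \in \Delta^\circ$ by (\ref{eq:delta}), and
\begin{equation*}
\varphi(\delta\gamma^{-j}\delta') = \varphi(\delta)+\varphi(\delta')-j\varphi(\gamma) + \varphi\big(n^-_\delta\, \gamma^{-j}n^+_{\delta'}\gamma^j\big).
\end{equation*}
The last term tends to $0$, so it vanishes for large $j$. Taking the Zariski closure in $j$, and then in $\delta,\delta'$, we find that $\varphi(n^-n^+)=0$ wherever it is defined on $N^-\times N^+$. But in the image of the homomorphism $\mathrm{SL}_2(\R)\to R$ associated to $\beta$, this function is $\pm\chi(\beta^\vee)\log|1+xy|$, where $x,y$ are the parameters of $n^-,n^+$. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:recurrence}}
\label{ss:pigeonhole}

Let $\rho_0$ bound the distance from $x$ to $(\ell(x)+v)\cap u(x)$ when $|\alpha_0(x)v|\leq 1$, and let $m$ be given by Lemma \ref{lem:distortion} for $\rho_0$. Fix a small $\epsilon>0$, take $n$ large, and set $T = mn$. The constants below depend neither on $\epsilon$ nor on $n$.

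\paragraph*{Choice of the leaves}
Let $\mathcal{T}$ be the set of $(T,\epsilon)$-typical points of $S_T(p)$. On $S_T(p)$, the function $\sigma(\alpha_T(x))$ varies by a bounded amount. By (\ref{eq:conformal}), there is thus $\rho>0$ such that
\begin{equation*}
e^{-C\epsilon n}|v|/\rho \leq |\alpha_0(x)v| \leq |v|/\rho \qquad \text{for } x \in \mathcal{T},\ v \in E_\chi.
\end{equation*}
Lemma \ref{lem:many}, with this $\rho$ and $s = c_0n/2$, gives a finite set $\mathcal{X}\subset F_0$ with at least $e^{c_2n}$ elements, where $c_2 = c_0c_1/2$. For $v\in\mathcal{X}$, let $\psi_v : \ell_0\to\ell_0+v$ be the unstable holonomy.

Let $x \in \mathcal{T}$. All the points $\psi_v(x)$ lie in $W^u_{\rho_0}(x)$. If $v \neq v'$, then (\ref{eq:expansion}) gives
\begin{equation*}
|\alpha_n(\psi_v(x))(v'-v)| \geq c\,e^{(c_0/2-C\epsilon)n}.
\end{equation*}
This is large, so $f^n\psi_v(x)$ and $f^n\psi_{v'}(x)$ are far apart in $\tM$. Hence the elements $\alpha_n(\psi_v(x))$, $v\in\mathcal{X}$, are pairwise distinct.

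\paragraph*{Choice of the point}
Fix $v\in\mathcal{X}$. Cover $\psi_v(\mathcal{T})$ with bounded overlap by sets $S_n(y)$ with $y \in \psi_v(\mathcal{T})$. By Lemma \ref{lem:distortion}, they all lie in $\psi_v(f^{-T}W^s_2(f^Tp))$, whose measure is at most $C\mu(\mathcal{T})$. Apply Lemma \ref{lem:lln} in each of them. The set of $x \in \mathcal{T}$ such that $\psi_v(x)$ is not $(n,\epsilon)$-typical then has measure at most $C\epsilon\mu(\mathcal{T})$. Averaging over $v$, we find $x \in \mathcal{T}$ such that $\psi_v(x)$ is $(n,\epsilon)$-typical for at least half of the $v \in \mathcal{X}$. Let $\Pi \subset\Lambda$ be the set of the corresponding elements $\alpha_n(\psi_v(x))$.

\paragraph*{Tracking a ray}
We claim that $z(\Pi)$ has diameter at most $C\sqrt{\epsilon}\,n$. Put $z_0 = z(\alpha_0(x))$ and $L = n|\lambda|$. The points $z(\alpha_0(\psi_v(x)))$ are at bounded distance from $z_0$. So $z(\Pi)$ lies in the ball of radius $L+2\epsilon n$ around $z_0$, which proves the claim if $\lambda=0$.

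Otherwise, take $2\epsilon<|\lambda|$. The formula $b(z(g)) = \langle\lambda,\sigma(g)\rangle/|\lambda|$ defines a Busemann function on $R/K$, which is convex and $1$-Lipschitz. By typicality, $b \leq b(z_0)-L+2\epsilon n$ on $z(\Pi)$. The midpoint of two points $z_1,z_2\in z(\Pi)$ satisfies the same inequality, so it is at distance at least $L-2\epsilon n$ from $z_0$. Nonpositive curvature gives
\begin{equation*}
\tfrac14\,\mathrm{dist}(z_1,z_2)^2 \leq (L+2\epsilon n)^2-(L-2\epsilon n)^2 = 8|\lambda|\epsilon n^2,
\end{equation*}
and the claim follows.

\paragraph*{Conclusion}
The set $z(\Pi)$ is covered by $e^{C\sqrt{\epsilon}n}$ unit balls, while $\Pi$ has at least $\frac12e^{c_2n}$ elements. Fix $\epsilon$ with $C\sqrt{\epsilon}<c_2$ and let $n \to\infty$. We obtain arbitrarily large sets $\Pi'\subset\Lambda$ on which $t$ is constant, and such that $r(\alpha\alpha'^{-1})$ stays in a fixed compact set for $\alpha,\alpha'\in\Pi'$. Moreover, all the leaves $\alpha\, u(x)$, $\alpha\in\Pi'$, meet a fixed compact subset of $\tM$.

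Unstable leaves are dense in $M$. So after multiplying each $\alpha$ on the left by an element of a fixed finite subset of $\Gamma$, we may assume that all the leaves $\alpha\,u(x)$ meet $B$. The sets $\Pi'$ are still arbitrarily large. By compactness, one of them contains distinct $\alpha,\alpha'$ with $r(\alpha\alpha'^{-1})\in\Theta$. We take $\delta=\alpha\alpha'^{-1}$. \qed

\section{Proof of the classification theorem}
\label{s:proof}

\subsection{Unipotent elements in the fundamental group}
\label{ss:zassenhaus}

Let $\Gamma_*$ be the set of $\delta \in \Gamma$ such that $\hol(\delta)\in V$ and $\delta\ell$ is parallel to $\ell$ for every stable leaf $\ell$. It is a normal subgroup of $\Lambda$.

Suppose that $\delta\in\Gamma$ and $\hol(\delta) \in V$. The leaf $\delta\ell(x)$ meets $u(x)$ if and only if $\ell(x)$ meets $\delta^{-1}u(x)$. By Lemma \ref{lem:continuation}, the set of such $x$ is saturated by both foliations. So $\delta\in\Gamma_*$ as soon as this set is nonempty, and $\delta$ then also sends each unstable leaf to a parallel one. If moreover $\hol(\delta)=1$, then $\delta$ fixes every leaf by Lemma \ref{lem:proper}(2), hence every point. Thus $\hol$ embeds $\Gamma_*$ into $V$.

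\begin{prop}
\label{prop:translation}
The group $\Gamma_*$ is not trivial.
\end{prop}

\begin{proof}
Choose a stable disc $B$ around $p$, and an open neighbourhood $\Omega$ of $\xi(\ell_0)$ whose closure is transverse to $\eta(u(x))$ for all $x\in B$. Let $\Sigma$ be the set of stable leaves which meet $u_0$ and have their flag in $\Omega$. By Lemma \ref{lem:continuation}, $u_0$ can be replaced in this definition by any unstable leaf meeting $B$.

Say that $\alpha \in\Lambda$ \textit{preserves $\Sigma$ over} $\Omega'\subset\Omega$ if $\alpha\Omega'\subset\Omega$ and if, for leaves $\ell$ with flag in $\Omega'$, we have $\ell \in \Sigma \Leftrightarrow \alpha\ell\in\Sigma$. An element $\alpha$ which sends some unstable leaf meeting $B$ to another one preserves $\Sigma$ over $\Omega\cap\alpha^{-1}\Omega$.

Exhaust $\Omega$ by compact neighbourhoods $\Omega_1 \subset \Omega_2\subset\cdots$ of $\xi(\ell_0)$. Choose a basis $(\Theta_n)$ of neighbourhoods of the identity in $R$ with $\Theta_n\Omega_n\subset\Omega_{n+1}$ and $\Theta_{n+1}^2\subset\Theta_n$. Put
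\begin{equation*}
\cD_n = \{\delta\in\Gamma : r(\delta)\in\Theta_n \text{ and } \delta \text{ preserves }\Sigma\text{ over }\Omega_n\}.
\end{equation*}
These sets decrease, and $\cD_{n+1}^2\subset\cD_n$. So for large $n$ the Zariski closure of $r(\cD_n)$ is a fixed algebraic subgroup $Z$ of $R$. By Proposition \ref{prop:recurrence}, each $\cD_n$ contains an element $\delta\neq1$.

It is enough to prove that $Z$ is finite. Indeed, for large $n$ we then have $r(\delta)=1$, and $\delta\ell_0$ meets $u_0$, so that $\delta\in\Gamma_*$.

\textit{The group $Z$ is normal.} Let $\delta'\in\Delta$ and $\alpha = \gamma^{-j}\delta'\gamma^{-j}$ with $j$ large. Then $\alpha\bar{\Omega}\subset\Omega$. The leaf $\gamma^j\delta'^{-1}u_0$ meets $B$, and $\alpha$ sends it to $u_0$. Hence $\alpha$ preserves $\Sigma$ over $\Omega$. Given $n$, it follows that $\alpha^{-1}\cD_{n'}\alpha\subset\cD_n$ for large $n'$. So $r(\alpha)$ normalizes $Z$. Taking $\delta'=1$ and $\delta'=\gamma$, we see that $r(\gamma)$ normalizes $Z$, and then so does $r(\Delta)$. By Lemma \ref{lem:delta}, $Z$ is normal in $R$.

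\textit{The group $Z$ is finite.} Fix $j \geq 1$ with $\gamma^{-j}\bar{\Omega}\subset\Omega_1$. Let $n$ be large, $\delta \in \cD_n$ and $\alpha=\delta\gamma^{-j}$. Then $\alpha\Sigma\subset\Sigma$. Since $r(\alpha)$ is close to $r(\gamma)^{-j}$, the flags $\alpha^k\xi(\ell_0)$ converge to a fixed flag close to $\xi(\ell_0)$. At this flag, $\alpha$ acts on each of the bundles $\E_1,\ldots,\E_q$ with spectral radius less than $1$.

Going up the tower of affine bundles $X_0\to\cdots\to X_q$, we deduce that $\alpha^ko$ converges to a fixed point of $\alpha$ in $\cC$. By Lemma \ref{lem:proper}, the points $\alpha^k\ell_0\cap u_0$ converge, and the limit leaf is fixed by $\alpha$. As $t(\alpha)<0$, the map $\alpha^{-1}$ contracts this leaf, so $\alpha$ has a fixed point in $\tM$.

The integer $t(\alpha)$ does not depend on $\delta$, and $f$ has finitely many points of each period. So the elements $\delta\gamma^{-j}$, $\delta\in\cD_n$, lie in finitely many conjugacy classes. In a faithful representation of $\mathbf{R}$, the characteristic polynomial of $g\,r(\gamma)^{-j}$ is therefore constant for $g$ in the identity component of the complex points of $Z$. If this connected normal subgroup were not trivial, it would meet a maximal torus containing the semisimple element $r(\gamma)$ in a torus of positive dimension. The characteristic polynomial would not be constant there. Hence $Z$ is finite.
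\end{proof}

\subsection{A fibration by nilmanifolds}

Let $N\subset V$ be the Zariski closure of $\hol(\Gamma_*)$. It is a simply connected nilpotent group, normal in $G$, in which $\Gamma_*$ is cocompact.

\begin{lem}
\label{lem:action}
The action of $\Gamma_*$ on $\tM$ extends to a smooth, free and proper action of $N$, normalized by $\Lambda$, for which $\dev$ is equivariant.
\end{lem}

\begin{proof}
Let $x \in \tM$ and $n \in N$. We claim that there is a unique leaf parallel to $\ell(x)$ whose image by $D^s$ is $nD^s(x)$. By Lemma \ref{lem:proper}, $D^s$ maps the leaves parallel to $\ell(x)$ injectively onto a closed set. This set contains $\Gamma_*D^s(x)$.

Since $\Gamma_*$ is cocompact in $N$ and normalized by $\Gamma$, we can write $f^knf^{-k} = \delta_k b_k$, with $\delta_k \in\Gamma_*$ and $g_{f^kx}^{-1}\,b_k\,g_{f^kx}$ bounded in $N$. Lemma \ref{lem:proper}(1) then gives
\begin{equation*}
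(f^{-k}\delta_kf^k)\,D^s(x) = n\,f^{-k}b_k^{-1}D^s(f^kx) \longrightarrow nD^s(x),
\end{equation*}
which proves the claim. The same holds for $u(x)$.

The two leaves obtained in this way meet, and we define $n\cdot x$ as their intersection. By uniqueness this is an action, which extends that of $\Gamma_*$ and is normalized by $\Lambda$. By Lemma \ref{lem:proper} it is continuous. The point $n^{-1}\dev(n\cdot x)$ lies in the discrete set $g_x(Q^s\cap Q^u)y_0$ and depends continuously on $n$, so it equals $\dev(x)$. Thus $\dev$ is equivariant and the action is smooth. It is proper because the cocompact subgroup $\Gamma_*$ acts properly. It is free because $N$ has no nontrivial compact subgroup.
\end{proof}

\begin{prop}
\label{prop:solvable}
If a transitive Anosov diffeomorphism of $M$ has a model over $M$, then $\pi_1(M)$ is virtually polycyclic.
\end{prop}

\begin{proof}
We argue by induction on $\dim M$, and we may pass to subgroups of finite index in $\Lambda$. So we are in the setting above, with $\dim N>0$ by Proposition \ref{prop:translation}. By Lemma \ref{lem:action}, $\Gamma_*$ is a lattice in $N$, hence polycyclic. By Selberg's lemma, we may also assume that the image of $\Lambda$ in $G/N$ is torsion free, which changes neither $\Gamma_*$ nor $N$.

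The group $\Gamma/\Gamma_*$ acts properly and cocompactly on the simply connected manifold $N\backslash\tM$. Suppose that $\delta\in\Gamma$ preserves the $N$-orbit of $x$. Its class in $\Gamma/\Gamma_*$ has finite order, so $\hol(\delta)\in N$. Moreover $\delta\ell(x)$ meets $u(x)$, so $\delta\in\Gamma_*$. The action is therefore free, and the quotient is a closed manifold $M_1$ with $\dim M_1<\dim M$.

If $M_1$ is a point, we are done. Otherwise $f$ induces a transitive diffeomorphism of $M_1$. It is Anosov, since its derivative is the quotient of that of $f$ by an invariant subbundle. The map $\dev$ induces a model of it over $M_1$, with values in $G/HN$. By induction $\Gamma/\Gamma_*$ is virtually polycyclic, and so is $\Gamma$.
\end{proof}

\subsection{End of the proof}
\label{ss:end}

We now prove Theorem \ref{thm:main}. Take the model of Proposition \ref{prop:model}(1). Pass to a normal subgroup of finite index in $\Lambda$ and to the Zariski closure of the holonomy, as at the end of Section \ref{s:model}.

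By Proposition \ref{prop:solvable}, $\Lambda$ is virtually solvable. So $G$ is solvable, $R$ is a torus, and both flag manifolds are points. By Lemma \ref{lem:continuation}, every stable leaf meets every unstable leaf. Hence $\Gamma_* = \Gamma\cap\hol^{-1}(V)$, and this group contains $[\Lambda,\Lambda]$. The Lie algebra of $N$ thus contains the derived algebra of that of $G$. In particular $N$ contains the subgroups $N^\pm<G$ of Section \ref{ss:frames}, so its orbits in $\tM$ are open. By Lemma \ref{lem:action}, $N$ acts simply transitively on $\tM$, which we identify with $N$. The lattice $\Gamma_*$ acts cocompactly, so it has finite index in the fundamental group of the original manifold $M$.

Finally, let $\phi$ be a lift to $\tM$ of any automorphism of the geometric structure of $M$, for instance a deck transformation. It normalizes $\pi_1(M)$, and it acts on the Lie algebra of vector fields of Proposition \ref{prop:model}(1). So it normalizes the identity component of the Zariski closure of $\hol(\pi_1(M))$, which is $N$. A diffeomorphism of $N$ which normalizes the left translations belongs to $N\rtimes\Aut(N)$. Therefore $M = \pi_1(M)\backslash N$ is an infranilmanifold, and all automorphisms of the structure are affine. \qed

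\section{Appendix: the law of large numbers}

We prove Lemma \ref{lem:lln}, and the existence of a periodic point with $r(\gamma)$ $\R$-regular. We rely on two results about a Zariski connected reductive group $R$.

\begin{enumerate}
\item Every Zariski dense subsemigroup of $R$ contains an $\R$-regular element (\cite{bl}, \cite{prasad}).
\item Let $b_1,b_2,\ldots$ be independent elements of $R$ with the same law. Assume that this law has a finite first moment and that its support generates a Zariski dense semigroup. There is a vector $\lambda'$ in the closed Weyl chamber with the following property. Both the Cartan projection of $b_n\cdots b_1$ and the Iwasawa cocycle $\sigma(b_n\cdots b_1g)-\sigma(g)$, divided by $n$, tend to $\lambda'$ in probability, uniformly in $g\in R$ (\cite{bq}, Chapters 10 and 13).
\end{enumerate}

Take a Markov partition of $f$ with small rectangles \cite{bowen}, and lift each rectangle to $\tM$. Changing the choice of $\alpha_n(x)$ multiplies it on the left by an element of a finite set, which changes the quantities in Lemma \ref{lem:lln} by a bounded amount. So we may assume that $\alpha_n(x)$ sends $x$ to the lifted rectangle given by the $n$-th symbol of a coding of $x$. Then $\alpha_n(x)\alpha_{n+1}(x)^{-1}$ depends only on the symbols at times $n$ and $n+1$.

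Fix a rectangle containing in its interior a periodic point whose orbit avoids all boundaries. Let $\Lambda^+$ be the set of elements $\alpha_0(x)\alpha_n(x)^{-1}$, where $n\geq1$ and the symbols of $x$ at times $0$ and $n$ are this rectangle. It is a semigroup. Each of its elements comes from a periodic coding, and so has a fixed point in $\tM$.

Define $\gamma$ and $\Delta$ with the lift of this periodic point. For $\delta\in\Delta$, the orbit of the homoclinic point $\delta\ell_0\cap u_0$ shows that $\gamma^{-j}\delta\gamma^{-j}\in\Lambda^+$ for large $j$. The Zariski closure of $r(\Lambda^+)$ is a group, so it contains $r(\gamma)$ and $r(\Delta)$. By Lemma \ref{lem:delta} it is $R$. The first quoted result now provides the $\R$-regular periodic point used in Section \ref{s:recurrence}.

A set $S_n(y)$ is covered by a bounded number of sets $f^{-n}(I)$, where $I$ is a stable plaque of a translate of a lifted rectangle. These sets have measure comparable to $\mu(S_n(y))$, so it suffices to treat one of them. There $\alpha_n(x)$ is constant. For the normalized Margulis measure, the symbols at times $n,n-1,\ldots,0$ form a fixed irreducible finite Markov chain, the reversed Parry chain \cite{rs}. The product
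\begin{equation*}
\alpha_0\alpha_n^{-1} = (\alpha_0\alpha_1^{-1})(\alpha_1\alpha_2^{-1})\cdots(\alpha_{n-1}\alpha_n^{-1})
\end{equation*}
is built by successive left multiplications along this chain.

Cut the trajectory at its visits to the chosen rectangle. The complete excursions give independent elements with the same law, whose support generates $\Lambda^+$. Their lengths have exponential tails, and we denote their mean by $\bar{n}$. In probability, the number of complete excursions is $n/\bar{n}+o(n)$, and the two incomplete ones have length $o(n)$. The second quoted result gives Lemma \ref{lem:lln} with $\lambda=\lambda'/\bar{n}$, since the distance from $z(\alpha_0)$ to $z(\alpha_n)$ is the norm of the Cartan projection of $r(\alpha_0\alpha_n^{-1})$. \qed

\end{document}
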